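\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=1.2in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\On}{\mathrm{O}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tfib}{tfib}
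\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{On the Gromoll filtration of Milnor spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a bounded power of $2$, the Gromoll filtration of the group $bP_{4k}$ of homotopy $(4k-1)$-spheres which bound parallelisable manifolds. In particular, every such sphere of odd order arises from a family of diffeomorphisms of the $6$-dimensional disc. The proof lifts signature classes along the linearisation map from a space of framed self-embeddings to the classifying space of the integral symplectic group, after profinite completion. It also gives, for every $k\geq3$, a topological $\R^6$-bundle over $S^{4k}$ whose Hirzebruch $L$-number is $2^{2k+2}$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of results}

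For $m\geq7$ the group $\Theta_m$ of homotopy $m$-spheres is isomorphic to $\pi_0(\Diff_\partial(D^{m-1}))$. A family of diffeomorphisms of $D^{m-i}$ with $i-1$ parameters may be regarded as one diffeomorphism of $D^{m-1}$, and this gives a homomorphism
\[
\pi_{i-1}(\Diff_\partial(D^{m-i}))\longrightarrow\Theta_m .
\]
Its image is denoted $\Gamma^m_i$. These subgroups form the filtration
\[
\Theta_m=\Gamma^m_1\supseteq\Gamma^m_2\supseteq\cdots\supseteq\Gamma^m_{m-3}=0
\]
introduced by Gromoll \cite{Gro} in his work on the differentiable sphere theorem. Cerf \cite{Cerf} proved that $\Gamma_2^m=\Theta_m$, and the last term vanishes by Hatcher's proof of the Smale conjecture \cite{Hat}. It is a long-standing problem to determine the terms in between, even on the cyclic subgroup $bP_{4k}\leq\Theta_{4k-1}$ generated by the Milnor sphere \cite{KM}.

Antonelli--Burghelea--Kahn \cite{ABK} used plumbing to find non-trivial elements of $bP_{4k}$ about halfway down the filtration, while Weiss \cite{W86,W93} found $2$-primary obstructions which prevent a generator from lying deep in it. By Burghelea--Lashof \cite{BL82} there are no odd-primary obstructions within the pseudoisotopy stable range. Both of these existence results need the dimension of the disc to grow linearly with $k$. Crowley--Schick \cite{CS} and Crowley--Schick--Steimle \cite{CSS} reached discs of dimension $7$ and $6$ respectively, but for spheres of a different kind, of dimension $8j+1$ or $8j+2$ and with non-zero $\alpha$-invariant.

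We approach the problem by the strategy which Bustamante and Randal-Williams \cite{BRW} used for solid tori. They express diffeomorphisms of a small manifold, by means of the Weiss fibre sequence, in terms of self-embeddings of its stabilisations, and study those through a linearisation map to Hermitian $K$-theory. For the disc $D^{2n}$ with $n$ odd this leads to maps
\[
\Omega^{2n}B\Top(2n)\xleftarrow{\ w\ }X_g\longrightarrow B\Sp_{2g}(\Z),
\]
where $X_g$ is the classifying space for framed self-embeddings of $W_{g,1}=D^{2n}\#(S^n\times S^n)^{\#g}$. In \cite{BRW} the linearisation map is plus-constructed, and its fibre is analysed in degrees below $n-1$. We need to work in all degrees with $n$ fixed. To do so we replace the plus-construction by profinite completion, and show that the linearisation map then becomes surjective on higher homotopy groups for suitable large $g$ (Theorem \ref{thm:lift}). This requires no calculation of the fibre.

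\begin{mainthm}\label{thm:A}
Let $h$ be odd with $3\leq h\leq 2k-3$. Then
\[
2^{h+2}\cdot bP_{4k}\ \subseteq\ \Gamma^{4k-1}_{2h-1}\cap bP_{4k}\ \subseteq\ 2^{h-3}\cdot bP_{4k}.
\]
In particular, for all $k\geq3$ every element of odd order in $bP_{4k}$ lies in the image of $\pi_{4k-8}(\Diff_\partial(D^6))\to\Theta_{4k-1}$.
\end{mainthm}

\begin{rem}
Define the \emph{depth} of $\Sigma\neq0$ to be the largest $i$ with $\Sigma\in\Gamma_i^{4k-1}$. Theorem \ref{thm:A} gives the depth of every non-zero $\Sigma\in bP_{4k}$ up to an error independent of $k$. If $\Sigma$ has odd order, then its depth is $4k-7$, $4k-6$ or $4k-5$. If $\Sigma$ has even order, let $a$ be maximal with $\Sigma\in2^a\cdot bP_{4k}$, so that $a\leq 2k-2$ by \cite{KM}. Then its depth lies between $2a-7$ and $2a+8$. To see this, take for $h$ the largest odd number $\leq a-2$, respectively the smallest odd number $\geq a+4$. When that $h$ is outside the range of the theorem, the bound follows from $\Gamma^{4k-1}_1=\Theta_{4k-1}$ or $\Gamma^{4k-1}_{4k-4}=0$.

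We do not determine the exact power of $2$, nor which spheres come from $D^5$ or $D^4$. The method says nothing about homotopy spheres outside $bP_{4k}$.
\end{rem}

The first inclusion in Theorem \ref{thm:A} is deduced from a result on Euclidean bundles. For $k\geq2$ let $\varepsilon_k\in\pi_{4k}(B\Top)$ be the image of the generator of $\pi_{4k}(\G/\Top)\cong\Z$ on which the Hirzebruch class $L_k$ takes the value $8$.

\begin{mainthm}\label{thm:B}
Let $n\geq3$ be odd and $h:=2k-n\geq3$. Then $2^{h+2}\varepsilon_k$ lies in the image of $\pi_{4k}(B\Top(2n))\to\pi_{4k}(B\Top)$.

In particular, for all $k\geq3$ there is a topological $\R^6$-bundle over $S^{4k}$ which is stably fibre homotopy trivial and has $\langle L_k,[S^{4k}]\rangle=2^{2k+2}$.
\end{mainthm}

\begin{rem}
It was Weiss \cite{W21} who discovered that rational Pontrjagin classes of $\R^d$-bundles over spheres can be non-zero above degree $2d$. This was developed by Kupers--Randal-Williams \cite{KRW}, by Galatius--Randal-Williams \cite{GRW23} in cohomology, and by Krannich--Kupers \cite{KK}, who obtain non-vanishing on spheres in all degrees. The rational content of Theorem \ref{thm:B} is therefore not new. What is needed for Theorem \ref{thm:A} is the particular multiple of $\varepsilon_k$, since $bP_{4k}$ is finite.
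\end{rem}

\begin{rem}
The higher homotopy groups of the profinite completion of $B\Sp_{2g}(\Z)$ do not vanish. In degree $2$ this reflects Deligne's central extension which is not residually finite \cite{Del}, and Krannich--Randal-Williams \cite{KrRW} have related that extension to Milnor spheres. Our argument may be seen as a higher-degree relative of theirs. For $\mathrm{SL}_N$, the stability of completed homology and its relation to $K$-theory are due to Calegari--Emerton \cite{CE} and Calegari \cite{Cal}. We prove the symplectic analogues that we use.
\end{rem}

\subsection*{Structure of the paper}
Section \ref{sec:emb} introduces the spaces $X_g$ and arranges them in a cube. In Section \ref{sec:weiss} we construct the map $w$, relate it to the signature, and show by multiple disjunction that the cube is highly cartesian. Section \ref{sec:sp} is algebraic: we show that the higher homotopy groups of the profinite completion of $B\Sp_{2g}(\Z)$ stabilise, and find classes of known signature in them. These results are combined in Section \ref{sec:proofs}, which also contains the index-theoretic proof of the second inclusion in Theorem \ref{thm:A}. Appendix \ref{sec:app} collects what we use about profinite spaces.

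\section{Manifolds and framed self-embeddings}\label{sec:emb}

Throughout, $n\geq3$ is odd and $d=2n$.

\subsection{The linearisation map}
Write $W_g=(S^n\times S^n)^{\#g}=W_{g,1}\cup D^d$, and let $\partial_-W_{g,1}\subset\partial W_{g,1}$ be a hemisphere. Let $\cE_g$ be the group-like monoid of smooth self-embeddings of $W_{g,1}$ which are the identity near $\partial_-W_{g,1}$ and are isotopic, through such embeddings, to a diffeomorphism fixing the whole boundary.

We give $W_{g,1}$ the framing $\ell$ of \cite[\S6.2]{BRW}. It is a boundary connected sum of $g$ copies of a framing of $W_{1,1}$ whose quadratic form vanishes on both core spheres. Let $\Fr_g$ be the space of framings which agree with $\ell$ near $\partial_-W_{g,1}$. Define $X_g$ to be the path component of $\ell$ in the homotopy quotient $\Fr_g\sslash\cE_g$, and let $T_g$ be its universal cover.

Put $\Lambda_g:=\Sp_{2g}(\Z)$. The action on $H_n(W_{g,1};\Z)$ gives the linearisation map $X_g\to B\Lambda_g$. We use the following known results.

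\begin{thm}\label{thm:known}\mbox{}
\begin{enumerate}
\item[(i)] For $g\geq2$ the homomorphism $\pi_1(X_g)\to\Lambda_g$ is injective. Its image is the finite-index subgroup preserving the quadratic form of $\ell$.
\item[(ii)] The homotopy groups of $T_g$ and of $B\Top(d)$ are finitely generated.
\end{enumerate}
\end{thm}

Part (i) is established in \cite[\S6.2]{BRW}, in the proof of Proposition 6.7, where the kernel is calculated for all $n$ and found to vanish for $n$ odd. Part (ii) is due to Kupers \cite{Kup}, who proves it for $B\Top(d)$ and for the higher homotopy groups of $\cE_g$. The higher homotopy groups of $\Fr_g$ are finite sums of homotopy groups of $\On(d)$.

\subsection{A cube of manifolds}\label{sec:cube}
Fix $g,m\geq2$ and write $[m]=\{1,\dots,m\}$. Choose a box in $\R^{d-1}$ with $m$ disjoint smaller boxes attached along one face. For $S\subseteq[m]$ let $R_S$ be the union of the large box with the small ones indexed by $S$. Form $W_S$ from $R_S\times[0,1]$ by taking an interior connected sum with $W_g$ over each of the small boxes, and put
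\[
\partial_-W_S=(R_S\times\{0\})\cup(\partial R_S\times[0,1]).
\]
After smoothing corners this is a model for $(W_{g|S|,1},\partial_-W_{g|S|,1})$. We frame the $W_S$ by restricting the framing $\ell$ of $W_{[m]}$.

Write $\cE(S)$, $\Fr(S)$, $X(S)$ and $T(S)$ for the corresponding spaces. Extending embeddings by the identity and framings by $\ell$ makes each of them a cube of pointed spaces. The manifold $W_\varnothing$ is a collar on $\partial_-W_\varnothing$, so $X(\varnothing)$ and $T(\varnothing)$ are contractible.

\section{Signatures, the Weiss sequence, and disjunction}\label{sec:weiss}

\subsection{Signatures}
The \emph{Hodge map} is the composition
\[
c:B\Lambda_g\longrightarrow B\Sp_{2g}(\R)\simeq B\U(g)\longrightarrow B\U .
\]
Let $\pi:E\to B$ be an oriented topological $W_g$-bundle, and $\tau$ be its vertical tangent microbundle, considered as an $\R^d$-bundle. The monodromy and the map to $B\U(g)$ determine a complex vector bundle $\zeta$ on $B$. We choose conventions so that, for a smooth bundle over a finite complex, $\zeta-\overline\zeta$ is the index of the fibrewise signature operator. The family signature theorem is the identity
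\begin{equation}\label{eq:sig}
\ch(\zeta-\overline\zeta)=\pi_*\Big(\sum_i2^{n-2i}L_i(\tau)\Big)\in H^*(B;\Q).
\end{equation}
It is due to Atiyah \cite{Ati} for smooth bundles, and holds for topological bundles by Meyer's formula \cite{Mey}; see \cite{RW}. For $h=2k-n$, which is odd, it says that
\begin{equation}\label{eq:sig2}
\pi_*L_k(\tau)=2^{h+1}\ch_h(\zeta).
\end{equation}

\subsection{The Weiss fibre sequence}
Let $\cE_g^{\Top}$ be the analogue of $\cE_g$ for locally flat topological embeddings. The topological Weiss fibre sequence (\cite{W21}, \cite[\S4]{Kup}, \cite[\S4.1]{BRW}) is
\[
B\Homeo_\partial(D^d)\longrightarrow B\Homeo_\partial(W_{g,1})\longrightarrow B\cE_g^{\Top},
\]
and its fibre is contractible by the Alexander trick. Forgetting smoothness therefore produces a topological $W_{g,1}$-bundle over $X_g$ with trivialised boundary, together with a trivialisation of its vertical tangent microbundle. This trivialisation need not be the standard one over the whole of the boundary.

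Gluing in $X_g\times D^d$ gives a $W_g$-bundle $\pi:E\to X_g$. Let $q:E\to X_g\times S^d$ collapse the copy of $W_{g,1}$ in each fibre to the basepoint. As $\tau$ is trivialised on the collapsed part, it is the pullback along $q$ of an $\R^d$-bundle $\omega$ which is trivialised over $X_g\times\{*\}$. We let
\[
w:X_g\longrightarrow\Omega^dB\Top(d)
\]
classify $\omega$. This construction is essentially that of \cite{W21}. We identify the components of a loop space with each other by translation.

Write $\wh Z$ for the profinite completion of a space $Z$ (see Appendix \ref{sec:app}). If $Z$ is simple with finitely generated homotopy groups then $\pi_i(\wh Z)=\pi_i(Z)\otimes\wh\Z$. We identify $\pi_{2h}(B\U)$ with $\Z$ using $\ch_h$.

\begin{prop}\label{prop:weiss}
Let $g\geq2$ and $h=2k-n\geq3$. Let $z\in\pi_{2h}(\wh{X_g})$, with image $c(z)\in\wh\Z$ under the Hodge map. Then $w(z)\in\pi_{4k}(B\Top(d))\otimes\wh\Z$ stabilises to
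\[
2^{h-2}c(z)\cdot\varepsilon_k\in\pi_{4k}(B\Top)\otimes\wh\Z .
\]
\end{prop}

\begin{proof}
We first show that $\omega$ is stably fibre homotopy trivial. The fibrewise Pontrjagin--Thom collapse for $\pi$, followed by $q$, is a section of the parametrised spectrum over $X_g$ whose fibre at $x$ is the Thom spectrum $(S^d)^{-\omega_x}$. By Atiyah duality for the stably framed manifold $S^d$, this amounts to a section of the stable spherical fibration $S^{d-\omega}$ over $X_g\times S^d$. As $q$ has degree one on each fibre, this section has degree $\pm1$ at each point, and so is a trivialisation. After changing it by a map $X_g\to\G$, it agrees with the given trivialisation over $X_g\times\{*\}$. Thus the stabilisation of $w$ lifts to a map
\[
v:X_g\longrightarrow\Omega^d(\G/\Top).
\]

Let $u\in H^{2h}(\Omega^d(\G/\Top);\Q)$ be the $d$-fold looping of $L_k$. It takes the value $8$ on the generator of $\pi_{2h}$. We have $v^*u=\pi_*L_k(\tau)$, so by \eqref{eq:sig2} the class $\alpha=u-2^{h+1}\ch_h$ is annihilated by pullback along
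\[
(v,c):X_g\longrightarrow\Omega^d_0(\G/\Top)\times B\U .
\]
The homology groups of $X_g$ are finitely generated, by Theorem \ref{thm:known} and because arithmetic groups are of type $F_\infty$. Hence some non-zero multiple of $\alpha$ is represented by a map to $K(\Z,2h)$ whose composition with $(v,c)$ is nullhomotopic. Completing, and using that $\wh\Z$ is torsion-free, we find that $8v(z)=2^{h+1}c(z)$, and so $v(z)=2^{h-2}c(z)$.
\end{proof}

\subsection{Disjunction}
For a cube $Y$ of pointed spaces, the total fibre $\tfib(Y)$ is the homotopy fibre of $Y(\varnothing)\to\holim_{S\neq\varnothing}Y(S)$. It can be calculated by taking homotopy fibres in one direction at a time, and it commutes with looping.

We use the multiple disjunction theorem of Goodwillie--Klein \cite[Theorem A]{GK}, in the form recalled in \cite[\S2]{GKK}. Let $P,Q_1,\dots,Q_r$, with $r\geq1$, be disjoint compact submanifolds of a $d$-manifold $M$ which are transverse to $\partial M$. Suppose that their handle dimensions $p,q_1,\dots,q_r$, relative to their intersections with $\partial M$, are at most $d-3$. Then the cube
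\[
S\longmapsto\Emb\Big(P,\,M\setminus\bigcup_{i\notin S}Q_i\Big)
\]
of spaces of embeddings fixed near $P\cap\partial M$ is $\big(1-p+\sum_i(d-q_i-2)\big)$-cartesian.

\begin{prop}\label{prop:cartesian}
The cube $T$ of Section \ref{sec:cube} has $\pi_i(\tfib(T))=0$ for $2\leq i\leq(m-1)(n-2)-n$.
\end{prop}

It is important that this range does not depend on $g$.

\begin{proof}
We have $\Omega^2T=\Omega^2X$, and there is a fibre sequence of cubes $\Omega\Fr\to\Omega X\to\cE$. For $i\geq1$ we have $\pi_i(\Fr(S))=\bigoplus_{s\in S}\pi_{n+i}(\On(d))^{2g}$, and the maps in the cube are the inclusions of summands. As $m\geq2$, the total fibre of $\Omega\Fr$ is contractible. Hence
\begin{equation}\label{eq:tfib1}
\pi_i(\tfib(T))\cong\pi_{i-1}(\tfib(\cE))\qquad\text{for }i\geq2 .
\end{equation}

The part of $W_{[m]}$ over the $s$th small box is obtained from a collar of its bottom face by attaching $2g$ handles of index $n$. Let $Q_s$ be the union of their cores, extended down to the bottom face. It consists of $2g$ disjoint neatly embedded $n$-discs. Let $P$ be a closed tubular neighbourhood of $Q_1$. For $S\subseteq\{2,\dots,m\}$ put $Y(S)=\Emb(P,W_{\{1\}\cup S})$, and consider the maps
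\[
\cE(S)\longrightarrow\cE(\{1\}\cup S)\longrightarrow Y(S)
\]
given by extension and restriction. They are natural in $S$, and their composition is constant.

By isotopy extension, the homotopy fibre of the second map is the space of self-embeddings which also fix $P$. Removing a regular neighbourhood of $P\cup\partial_-W_{\{1\}\cup S}$ leaves, over the first small box, only a collar of the top face. So what remains of $W_{\{1\}\cup S}$ is a copy of $W_S$ enlarged by a disc, and $\cE(S)$ maps to this homotopy fibre by an equivalence on identity components. Taking homotopy fibres in the direction of $1\in[m]$ first, we obtain
\begin{equation}\label{eq:tfib2}
\pi_{i-1}(\tfib(\cE))\cong\pi_i(\tfib(Y))\qquad\text{for }i\geq2 .
\end{equation}

Cutting the $s$th summand along $Q_s$ turns it into a disc. The inclusion of $W_{\{1\}\cup S}$ into $W_{[m]}\setminus\bigcup_{s\notin\{1\}\cup S}Q_s$ therefore induces an equivalence on spaces of embeddings of $P$. The Goodwillie--Klein theorem applies with $r=m-1$ and all handle dimensions equal to $n\leq d-3$. It shows that $Y$ is $(1-n+(m-1)(n-2))$-cartesian, and the claim follows from \eqref{eq:tfib1} and \eqref{eq:tfib2}.
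\end{proof}

\section{The profinite homotopy type of the symplectic group}\label{sec:sp}

Reduction $\Lambda_g\to\Sp_{2g}(\Z/N)$ is surjective, and we write $\Lambda_g(N)$ for its kernel. For $g\geq2$ every finite-index subgroup of $\Lambda_g$ contains some $\Lambda_g(N)$ \cite{BMS}, so the profinite completion of $\Lambda_g$ is $\wh\Lambda_g=\Sp_{2g}(\wh\Z)$. For $g\geq3$ the group $\Lambda_g$ is perfect.

\subsection{Completed cohomology}
For a prime $p$ let
\[
\cH^q_g:=\colim_NH^q(\Lambda_g(N);\F_p),
\]
where the integers $N$ are ordered by divisibility. This is the cohomology of the universal cover of $\wh{B\Lambda_g}$. It is a discrete $\wh\Lambda_g$-module, and there is a restriction map $r:\cH^q_g\to\cH^q_{g-1}$. The following argument is modelled on the use of affine groups in work on excision in $K$-theory \cite{SW}.

\begin{lem}\label{lem:inv}
For $g\geq2$ we have $r(\gamma x)=r(x)$ for all $x\in\cH^q_g$ and $\gamma\in\wh\Lambda_g$.
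\end{lem}

\begin{proof}
The $\gamma$ with $r\circ\gamma=r$ form a closed subgroup, so it is enough to treat a set of generators of $\Lambda_g$. Let $a_1,b_1,\dots,a_g,b_g$ be the symplectic basis. The stabiliser of $a_g$ is $J\rtimes\Lambda_{g-1}$, where $J$ is a Heisenberg group. Its intersection with $\Lambda_g(N)$ is $J(N)\rtimes\Lambda_{g-1}(N)$, where $J(N)$ is a central extension of $(N\Z)^{2g-2}$ by $N\Z$.

The inclusion $pN\Z\subset N\Z$ is zero on $H^1(-;\F_p)$, so $\colim_NH^*(J(N);\F_p)=\F_p$. It follows that inflation
\[
\cH^*_{g-1}\longrightarrow\colim_NH^*(J(N)\rtimes\Lambda_{g-1}(N);\F_p)
\]
is an isomorphism, and so $J$ acts trivially on its target. The map $r$ factors through a $J$-equivariant map to this target, so $r\circ\gamma=r$ for $\gamma\in J$. The same holds for the group $J'$ defined using $b_g$ in place of $a_g$.

It remains to see that $J$ and $J'$ generate $\Lambda_g$. They contain the transvections along $a_g$ and $b_g$ respectively. If $y\in\Z^{2g-2}$ is unimodular, then an element of $J$ takes $b_g$ to $b_g+y$, and an element of $J'$ takes $b_g+y$ to $y$. So the subgroup they generate also contains the transvections along $b_g+y$ and $y$. It therefore contains the transvections along all $a_i$, $b_i$ and $b_{i+1}-b_i$, and these generate $\Lambda_g$.
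\end{proof}

\begin{prop}\label{prop:stab}
For each $q$ and all sufficiently large $g$, independently of $p$, the group $\wh\Lambda_g$ acts trivially on $\cH^q_g$ and $r:\cH^q_g\to\cH^q_{g-1}$ is an isomorphism.
\end{prop}

\begin{proof}
We use induction on $q$, the case $q=0$ being clear. For $R=\Z$ or $\Z/N$, let $K_\bullet(R)$ be the semi-simplicial set whose $a$-simplices are the sequences of $a+1$ mutually orthogonal hyperbolic pairs in $R^{2g}$. Then $K_a(R)=\Sp_{2g}(R)/\Sp_{2(g-a-1)}(R)$, and so $\Lambda_g(N)\backslash K_\bullet(\Z)=K_\bullet(\Z/N)$. The unitary stable rank of these rings is bounded, so the connectivity of $K_\bullet(R)$ tends to infinity with $g$, uniformly in $R$ (\cite[Theorem 7.4]{MvdK}; see also \cite[\S5.4]{RWW}).

Take the colimit over $N$ of the spectral sequences for the $\Lambda_g(N)$-equivariant cohomology of $K_\bullet(\Z)$. For large $g$ its abutment in degree $q$ is $\cH_g^q$, and
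\[
E_1^{a,b}=\{\text{locally constant $\wh\Lambda_{g-a-1}$-equivariant functions }\wh\Lambda_g\to\cH^b_{g-a-1}\}.
\]
The row $E_1^{\bullet,0}$ is the colimit of the cochain complexes of the $K_\bullet(\Z/N)$. Multiplication gives a map of complexes $E_1^{\bullet,0}\otimes\cH^b_g\to E_1^{\bullet,b}$. For $b<q$ and $g$ large it is an isomorphism in degrees $a\leq q+2$, by the inductive hypothesis. Hence $E_2^{a,b}=0$ for $b<q$ and $1\leq a\leq q+1$, and the edge homomorphism
\[
\cH^q_g\longrightarrow\ker(d_1:E_1^{0,q}\to E_1^{1,q})
\]
is an isomorphism.

The edge homomorphism sends $x$ to the function $\gamma\mapsto r(\gamma x)$. By Lemma \ref{lem:inv} this is the constant function with value $r(x)$. So $r$ is injective, and by Lemma \ref{lem:inv} again the action on $\cH_g^q$ is trivial.

After increasing the bound on $g$ by one, the action on $\cH^q_{g-1}$ is trivial too, so each $y\in\cH^q_{g-1}$ defines a constant function in $E_1^{0,q}$. The two vertices of the standard $1$-simplex are exchanged by an element which centralises $\Lambda_{g-2}$, so both coface maps send this function to the constant function with value $r(y)$. It is therefore a $d_1$-cycle, and so $y$ lies in the image of $r$.
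\end{proof}

Applying the profinite Whitehead theorem (P3) to universal covers gives the following.

\begin{cor}\label{cor:stab}
For each $i\geq2$, the map $\pi_i(\wh{B\Lambda_{g-1}})\to\pi_i(\wh{B\Lambda_g})$ is an isomorphism for all sufficiently large $g$.\qed
\end{cor}

\subsection{Hermitian $K$-theory}
The Hodge map factors through the plus-construction $B\Lambda_g^+$.

\begin{lem}\label{lem:hodge}
For odd $h\geq3$, the image of $c:\pi_{2h}(B\Sp_\infty(\Z)^+)\to\pi_{2h}(B\U)=\Z$ contains $2$.
\end{lem}

\begin{proof}
It suffices to check this after tensoring with $\Z[\frac12]$ and with $\Z_2$. After inverting $2$, the forgetful and Hodge maps identify $\pi_i(B\Sp_\infty(\Z)^+)$ with the sum of the $(+1)$-eigenspace of duality on $K_i(\Z)$ and the $(-1)$-eigenspace of conjugation on $\pi_i(B\U)$. This is a consequence of work of Karoubi; see \cite[\S3]{FGV}. As $h$ is odd, $c$ is surjective after inverting $2$.

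The map $B\Sp_\infty(\Z)^+\to B\Sp_\infty(\Z[\frac12])^+$ is a $2$-local isomorphism on $\pi_{2h}$, by \cite[\S3]{CDH} together with \cite{HS}. By Berrick--Karoubi \cite{BK}, the $2$-completion of its target is the homotopy pullback of the $2$-completions of
\[
B\U\longrightarrow B\Sp\longleftarrow B\Sp_\infty(\F_3)^+ ,
\]
where $\Sp$ is the infinite compact symplectic group and the projection to $B\U$ is the Hodge map. The group $\pi_{2h}(B\Sp)$ is $0$ or $\Z/2$, so twice the generator of $\pi_{2h}(B\U)$ lifts to the pullback.
\end{proof}

\begin{lem}\label{lem:foursquares}
For odd $h\geq3$ and all sufficiently large $g$, there is a $y\in\pi_{2h}(B\Lambda_g^+)$ with $c(y)=16$ whose image in $\pi_{2h}(B\Sp_{2g}(\Z/N)^+)$ vanishes for every $N$.
\end{lem}

\begin{proof}
Choose $f\geq3$ and $x\in\pi_{2h}(B\Lambda_f^+)$ with $c(x)=2$. Let $\iota$ be the involution of $\Z^{2f}$ which fixes the $a_i$ and negates the $b_i$. It reverses the sign of the symplectic form. Give $\Z^{2f}\otimes\Z^4$ the tensor product of the symplectic and Euclidean forms, and define homomorphisms $\alpha,\beta:\Lambda_f\to\Lambda_{4f}$ by
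\[
\alpha(A)=A\otimes1,\qquad\beta(A)=\iota A\iota^{-1}\otimes1 .
\]
They pull $\zeta$ back to $\zeta^{\oplus4}$ and $\overline\zeta{}^{\oplus4}$ respectively. As $h$ is odd, $y:=\alpha_*x-\beta_*x$ has $c(y)=8+8=16$.

Write $N-1$ as a sum of four squares. Multiplication by the corresponding quaternion is an integral $4\times4$ matrix $M$ with $M^{t}M\equiv-1\bmod N$. Then $\iota\otimes M$ is symplectic modulo $N$, and conjugates the reduction of $\alpha$ to that of $\beta$. The two maps $B\Lambda_f^+\to B\Sp_{8f}(\Z/N)^+$ are therefore homotopic, and their target is simply connected, so $y$ maps to zero. For $g\geq4f$ we stabilise $y$.
\end{proof}

\begin{prop}\label{prop:class}
For odd $h\geq3$ and all sufficiently large $g$, the image of $c:\pi_{2h}(\wh{B\Lambda_g})\to\wh\Z$ contains $16$.
\end{prop}

\begin{proof}
Using a functorial plus-construction, form the map of fibre sequences of profinite spaces
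\[
\begin{array}{ccccc}
F&\longrightarrow&\wh{B\Lambda_g}&\longrightarrow&\lim_NB\Sp_{2g}(\Z/N)\\[2pt]
\downarrow&&\downarrow&&\downarrow\\[2pt]
F'&\longrightarrow&\wh{B\Lambda_g^+}&\longrightarrow&\lim_N\big(B\Sp_{2g}(\Z/N)^+\big)^{\wedge}.
\end{array}
\]
The middle and right-hand vertical maps are isomorphisms on $\F_p$-cohomology. The lower base and total space are simply connected, so $F'$ is connected with abelian fundamental group. The space $F$ is the universal cover of $\wh{B\Lambda_g}$. By Proposition \ref{prop:stab}, for large $g$ the group $\wh\Lambda_g$ acts trivially on $H^q(F;\F_p)$ for all $q\leq2h+1$ and all $p$.

By the comparison theorem (P5), $F\to F'$ is an isomorphism on $\F_p$-cohomology in these degrees. In particular $F'$ is simply connected, and by (P3) we have $\pi_{2h}(F)\cong\pi_{2h}(F')$. The class $y$ of Lemma \ref{lem:foursquares} vanishes in the lower base. It therefore lifts to $\pi_{2h}(F')$, and hence to $\pi_{2h}(F)=\pi_{2h}(\wh{B\Lambda_g})$.
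\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Strategy}
By Propositions \ref{prop:weiss} and \ref{prop:class}, to prove Theorem \ref{thm:B} we must lift a homotopy class from $\wh{B\Lambda_g}$ to $\wh{X_g}$. We do this over the whole punctured cube at once. Stability makes the bases look constant, and disjunction makes the homotopy limit of the fibres look contractible.

\begin{thm}\label{thm:lift}
Let $j\geq4$ and $m\geq j+n+1$. For all sufficiently large $g$, the linearisation map induces a surjection
\[
\pi_j(\wh{X_{mg}})\longrightarrow\pi_j(\wh{B\Lambda_{mg}}).
\]
\end{thm}

\begin{proof}
Consider the cubes of Section \ref{sec:cube}, and let $A(S)$ be the profinite completion of $B\pi_1(X(S))$. By Theorem \ref{thm:known} (ii) and Lemma \ref{lem:fibre}, the fibre of $\wh{X(S)}\to A(S)$ is $\wh{T(S)}$. So there is a fibre sequence
\begin{equation}\label{eq:holim}
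\holim_{S\neq\varnothing}\wh{T(S)}\longrightarrow\holim_{S\neq\varnothing}\wh{X(S)}\longrightarrow\holim_{S\neq\varnothing}A(S).
\end{equation}

As $T(\varnothing)$ is contractible, the loop space of the left-hand term is $\tfib(\wh T)$. We have $\pi_i(\wh{T(S)})=\pi_i(T(S))\otimes\wh\Z$, and $\wh\Z$ is flat. Applying the five lemma in one direction of the cube at a time gives $\pi_i(\tfib(\wh T))=\pi_i(\tfib(T))\otimes\wh\Z$ for $i\geq2$. For $i=j-2$ this vanishes by Proposition \ref{prop:cartesian}, since $(m-1)(n-2)-n\geq j$. Thus $\pi_{j-1}$ of the left-hand term of \eqref{eq:holim} is zero, and the right-hand map is surjective on $\pi_j$.

For $S\neq\varnothing$, Theorem \ref{thm:known} (i) and (P1) show that $A(S)$ is a finite cover of $\wh{B\Lambda_{g|S|}}$. By Corollary \ref{cor:stab} we may take $g$ so large that all the maps $A(S)\to A([m])$ with $S\neq\varnothing$ are isomorphisms on $\pi_i$ for $2\leq i\leq j+m$. Their fibres then have $\pi_i=0$ for $2\leq i<j+m$. The poset of non-empty subsets of $[m]$ has dimension $m-1$, so the homotopy limit of these fibres has $\pi_{j-1}=0$. The poset is also contractible, so this homotopy limit is the fibre of
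\[
\holim_{S\neq\varnothing}A(S)\longrightarrow A([m]).
\]
This map is therefore surjective on $\pi_j$.

We conclude that $\holim_{S\neq\varnothing}\wh{X(S)}\to A([m])$ is surjective on $\pi_j$. It factors through $\wh{X([m])}=\wh{X_{mg}}$, and $\pi_j(A([m]))=\pi_j(\wh{B\Lambda_{mg}})$.
\end{proof}

\subsection{Euclidean bundles: Theorem \ref{thm:B}}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Proposition \ref{prop:class} and Theorem \ref{thm:lift} with $j=2h$, there are a $g$ and a class $z\in\pi_{2h}(\wh{X_g})$ with $c(z)=16$. By Proposition \ref{prop:weiss}, $w(z)$ stabilises to $2^{h+2}\varepsilon_k$. So if $C$ denotes the cokernel of $\pi_{4k}(B\Top(d))\to\pi_{4k}(B\Top)$, then $2^{h+2}\varepsilon_k$ vanishes in $C\otimes\wh\Z$. As $C$ is finitely generated, it vanishes in $C$.

For $n=3$ we have $h=2k-3$, and the value of $L_k$ is $8\cdot2^{2k-1}=2^{2k+2}$.
\end{proof}

\subsection{The Gromoll filtration: Theorem \ref{thm:A}}
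Let $h$ be as in Theorem \ref{thm:A}, and put $n=2k-h$ and $d=2n$. Then $n\geq3$ is odd. We use two standard facts from smoothing theory and surgery. Firstly, Morlet's isomorphism
\[
\pi_{2h-2}(\Diff_\partial(D^d))\cong\pi_{4k-1}(\Top(d)/\On(d))
\]
identifies the homomorphism defining $\Gamma^{4k-1}_{2h-1}$, up to sign, with stabilisation to $\pi_{4k-1}(\Top/\On)\cong\Theta_{4k-1}$ (\cite{BL74}; see also \cite[\S2]{CS}). Secondly, the boundary map $\pi_{4k}(B\Top)\to\pi_{4k-1}(\Top/\On)$ takes $\varepsilon_k$ to a generator $\Sigma_M$ of $bP_{4k}$ \cite{KM,KS}.

\begin{proof}[Proof of the first inclusion]
By Theorem \ref{thm:B} the class $2^{h+2}\varepsilon_k$ lifts to $\pi_{4k}(B\Top(d))$. The boundary of this lift is an element of $\pi_{4k-1}(\Top(d)/\On(d))$ which stabilises to $2^{h+2}\Sigma_M$. The last sentence of the theorem follows from the case $h=2k-3$, because elements of odd order are divisible by every power of $2$.
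\end{proof}

The second inclusion is an integrality theorem for the signature, in the spirit of \cite{AD} and \cite{W93}. We compare the Hodge bundle with a $K$-theoretic pushforward which depends only on the $K$-oriented spherical fibration underlying the vertical tangent bundle.

\begin{proof}[Proof of the second inclusion]
Let $\xi:S^{2h-1}\to B\Diff_\partial(D^d)$ correspond to an element of $\pi_{4k-1}(\Top(d)/\On(d))$ which stabilises to $t\Sigma_M$, for an integer $t$. We shall show that $2^h$ divides $8t$.

For large $g$ the group $H_{2h-1}(B\Diff_\partial(W_{g,1});\Q)$ vanishes, because the stable rational cohomology is concentrated in even degrees \cite{GRW14,GRW18}. Embed $D^d$ in the interior of $W_{g,1}$. The resulting map $S^{2h-1}\to B\Diff_\partial(W_{g,1})$ then factors through a finite complex $B$ in which the fundamental class of $S^{2h-1}$ is rationally zero. Let $B'=B\cup D^{2h}$ be the mapping cone of $S^{2h-1}\to B$. The class $e\in H^{2h}(B';\Q)$ dual to the new cell is non-zero.

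By the Alexander trick, the smooth $W_g$-bundle over $B$ extends to a topological bundle $\pi:E\to B'$. Its vertical tangent microbundle $\tau$ has a vector bundle structure outside the interior of the $4k$-cell $D^d\times D^{2h}$. The obstruction to extending this structure over the cell is the class corresponding to $\xi$ under Morlet's isomorphism, so stably it is $\pm t\Sigma_M$. Let $\kappa:E\to S^{4k}$ collapse the complement of this cell. For a suitable orientation of $S^{4k}$ we then have a stable equivalence
\[
\tau\cong V+\kappa^*(t\varepsilon_k),
\]
where $V$ is a stable vector bundle which over $B$ is the smooth vertical tangent bundle. In particular
\begin{equation}\label{eq:diffL}
\pi_*\big(L_k(\tau)-L_k(V)\big)=\pm8t\cdot e .
\end{equation}

The bundle $E$ contains a trivial disc bundle, and $W_g$ is $2$-connected, so $V$ has a spin structure. Together with a fibre homotopy trivialisation of $\varepsilon_k$, this gives a $K$-theory Thom class $\lambda$ for $\tau$. Over $B$ it is the Atiyah--Bott--Shapiro class, and $\ch(\lambda)$ is $\wh A(V)^{-1}$ times the cohomological Thom class. As $\tau$ is a genuine $\R^{2n}$-bundle, $\lambda$ lies in the $K$-theory of a Thom \emph{space}. We may therefore apply the Adams operation $\psi^2$, and define $\rho\in K^0(E)$ by $\psi^2(\lambda)=\rho\cdot\lambda$.

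In terms of the Pontrjagin roots $x_i$ of $V$ we have $\ch(\rho)=2^n\prod\cosh(x_i/2)$. The Riemann--Roch formula for the pushforward $\pi_!$ defined by $\lambda$ then gives
\begin{equation}\label{eq:RR}
\ch(\pi_!\rho)=\pi_*\Big(2^n\prod\frac{x_i/2}{\tanh(x_i/2)}\Big)=\pi_*\Big(\sum_i2^{n-2i}L_i(V)\Big).
\end{equation}

Over $B$ the class $\rho$ is the full spinor bundle $\Delta^++\Delta^-$. Indeed, in the representation ring of $\mathrm{Spin}(2n)$, which is a domain, the Euler class $\Delta^+-\Delta^-$ satisfies
\[
\psi^2(\Delta^+-\Delta^-)=(\Delta^++\Delta^-)(\Delta^+-\Delta^-).
\]
The Dirac operator twisted by $\Delta^++\Delta^-$ is the signature operator. By the index theorem for families \cite{AS}, the class $\zeta-\overline\zeta-\pi_!\rho\in K^0(B')$ therefore vanishes on $B$. So it is pulled back from $\widetilde K^0(S^{2h})$, and its Chern character is an integer multiple of $e$.

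On the other hand, by \eqref{eq:sig}, \eqref{eq:diffL} and \eqref{eq:RR}, this Chern character in degree $2h$ is $\pm2^{n-2k}\cdot8t\cdot e$. As $e\neq0$ and $2k-n=h$, we conclude that $2^h$ divides $8t$.
\end{proof}

\appendix
\section{Some facts about profinite spaces}\label{sec:app}

A profinite space is a pro-object in the $\infty$-category of spaces which have finitely many components and finitely many non-zero homotopy groups, all finite. Its homotopy groups are the limits, and its $\F_p$-cohomology groups the colimits, of those of its terms. Profinite completion $Z\mapsto\wh Z$ is left adjoint to taking the homotopy limit. We use the following facts about pointed connected objects, for which see \cite[\S\S3--6]{AM}, \cite[\S3]{Sul} and \cite[Appendix E]{Lur}.

\begin{enumerate}
\item[(P1)] We have $H^*(\wh Z;\F_p)=H^*(Z;\F_p)$, and $\pi_1(\wh Z)$ is the profinite completion of $\pi_1(Z)$. The finite covers of $\wh Z$ are the completions of the finite covers $Z'$ of $Z$. Hence the universal cover of $\wh Z$ has cohomology $\colim_{Z'}H^*(Z';\F_p)$.
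\item[(P2)] If $Z$ is simple with finitely generated homotopy groups, then $\pi_i(\wh Z)=\pi_i(Z)\otimes\wh\Z$.
\item[(P3)] A map of simply connected profinite spaces which is an isomorphism on $H^i(-;\F_p)$ for all $i\leq q+1$ and all $p$ is an isomorphism on $\pi_i$ for $i\leq q$.
\item[(P4)] Profinite spaces admit homotopy limits. A fibre sequence of profinite spaces has a long exact sequence of homotopy groups and a Serre spectral sequence in $\F_p$-cohomology.
\end{enumerate}
We also use Zeeman's comparison theorem \cite{Zee} in the following form.
\begin{enumerate}
\item[(P5)] Consider a map of first-quadrant cohomological spectral sequences of $\F_p$-vector spaces which is an isomorphism on abutments and on $E_2^{*,0}$. Suppose that both satisfy $E_2^{a,b}=E_2^{a,0}\otimes E_2^{0,b}$ for $b\leq q$, compatibly with the map. Then it is an isomorphism on $E_2^{0,b}$ for $b\leq q$.
\end{enumerate}

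The following is a case of the fibration theorem of \cite[\S5]{AM}. We give the proof to make clear that the fundamental group need not be good in the sense of Serre.

\begin{lem}\label{lem:fibre}
Let $Z$ be a connected space with fundamental group $\Pi$, whose universal cover $T$ has finitely generated homotopy groups. Then $\wh T\to\wh Z\to\wh{B\Pi}$ is a fibre sequence.
\end{lem}

\begin{proof}
Let $F$ be the fibre of $\wh Z\to\wh{B\Pi}$. This map is an isomorphism on $\pi_1$, so $F$ is also the fibre of the map of universal covers. In particular it is connected with abelian fundamental group.

Take the colimit of the Serre spectral sequences of $T\to Z'\to B\Pi'$ over the finite-index normal subgroups $\Pi'\leq\Pi$. Each $H^b(T;\F_p)$ is finite, so is a trivial module for $\Pi'$ small enough. The colimit therefore has
\[
E_2^{a,b}=\big(\colim_{\Pi'}H^a(\Pi';\F_p)\big)\otimes H^b(T;\F_p).
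\]
It receives a map from the Serre spectral sequence of the map of universal covers of $\wh Z$ and $\wh{B\Pi}$. By (P1) this is an isomorphism on $E_2^{*,0}$ and on abutments. By (P5) we get $H^*(F;\F_p)\cong H^*(T;\F_p)$ for all $p$. Hence $F$ is simply connected, and $\wh T\to F$ is an equivalence by (P3).
\end{proof}

\begin{thebibliography}{GRW23}

\bibitem[ABK72]{ABK} P.~Antonelli, D.~Burghelea, and P.~J. Kahn, \emph{The non-finite homotopy type of some diffeomorphism groups}, Topology \textbf{11} (1972).

\bibitem[AD72]{AD} M.~F. Atiyah and J.~L. Dupont, \emph{Vector fields with finite singularities}, Acta Math. \textbf{128} (1972).

\bibitem[AM69]{AM} M.~Artin and B.~Mazur, \emph{Etale homotopy}, Lecture Notes in Math. 100, Springer, 1969.

\bibitem[AS71]{AS} M.~F. Atiyah and I.~M. Singer, \emph{The index of elliptic operators. IV}, Ann. of Math. \textbf{93} (1971).

\bibitem[Ati69]{Ati} M.~F. Atiyah, \emph{The signature of fibre-bundles}, Global Analysis, Univ. Tokyo Press, 1969.

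\bibitem[BK05]{BK} A.~J. Berrick and M.~Karoubi, \emph{Hermitian $K$-theory of the integers}, Amer. J. Math. \textbf{127} (2005).

\bibitem[BL74]{BL74} D.~Burghelea and R.~Lashof, \emph{The homotopy type of the space of diffeomorphisms. I}, Trans. Amer. Math. Soc. \textbf{196} (1974).

\bibitem[BL82]{BL82} D.~Burghelea and R.~Lashof, \emph{Geometric transfer and the homotopy type of the automorphism groups of a manifold}, Trans. Amer. Math. Soc. \textbf{269} (1982).

\bibitem[BMS67]{BMS} H.~Bass, J.~Milnor, and J.-P. Serre, \emph{Solution of the congruence subgroup problem for $\mathrm{SL}_n$ $(n\geq3)$ and $\mathrm{Sp}_{2n}$ $(n\geq2)$}, Publ. Math. IH\'ES \textbf{33} (1967).

\bibitem[BRW20]{BRW} M.~Bustamante and O.~Randal-Williams, \emph{On automorphisms of high-dimensional solid tori}, arXiv:2010.10887.

\bibitem[Cal15]{Cal} F.~Calegari, \emph{The stable homology of congruence subgroups}, Geom. Topol. \textbf{19} (2015).

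\bibitem[CDH+20]{CDH} B.~Calm\`es, E.~Dotto, Y.~Harpaz, F.~Hebestreit, M.~Land, K.~Moi, D.~Nardin, T.~Nikolaus, and W.~Steimle, \emph{Hermitian K-theory for stable $\infty$-categories III: Grothendieck--Witt groups of rings}, arXiv:2009.07225.

\bibitem[CE16]{CE} F.~Calegari and M.~Emerton, \emph{Homological stability for completed homology}, Math. Ann. \textbf{364} (2016).

\bibitem[Cer70]{Cerf} J.~Cerf, \emph{La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie}, Publ. Math. IH\'ES \textbf{39} (1970).

\bibitem[CS13]{CS} D.~Crowley and T.~Schick, \emph{The Gromoll filtration, KO-characteristic classes and metrics of positive scalar curvature}, Geom. Topol. \textbf{17} (2013).

\bibitem[CSS18]{CSS} D.~Crowley, T.~Schick, and W.~Steimle, \emph{The Gromoll filtration, Toda brackets and positive scalar curvature}, J. Topol. \textbf{11} (2018).

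\bibitem[Del78]{Del} P.~Deligne, \emph{Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques}, C. R. Acad. Sci. Paris \textbf{287} (1978).

\bibitem[FGV22]{FGV} T.~Feng, S.~Galatius, and A.~Venkatesh, \emph{The Galois action on symplectic $K$-theory}, Invent. Math. \textbf{230} (2022).

\bibitem[GK15]{GK} T.~G. Goodwillie and J.~R. Klein, \emph{Multiple disjunction for spaces of smooth embeddings}, J. Topol. \textbf{8} (2015).

\bibitem[GKK22]{GKK} T.~Goodwillie, M.~Krannich, and A.~Kupers, \emph{Stability of concordance embeddings}, arXiv:2207.13216.

\bibitem[Gro66]{Gro} D.~Gromoll, \emph{Differenzierbare Strukturen und Metriken positiver Kr\"ummung auf Sph\"aren}, Math. Ann. \textbf{164} (1966).

\bibitem[GRW14]{GRW14} S.~Galatius and O.~Randal-Williams, \emph{Stable moduli spaces of high-dimensional manifolds}, Acta Math. \textbf{212} (2014).

\bibitem[GRW18]{GRW18} S.~Galatius and O.~Randal-Williams, \emph{Homological stability for moduli spaces of high dimensional manifolds. I}, J. Amer. Math. Soc. \textbf{31} (2018).

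\bibitem[GRW23]{GRW23} S.~Galatius and O.~Randal-Williams, \emph{Algebraic independence of topological Pontryagin classes}, J. Reine Angew. Math. \textbf{802} (2023).

\bibitem[Hat83]{Hat} A.~E. Hatcher, \emph{A proof of the Smale conjecture, $\mathrm{Diff}(S^3)\simeq\mathrm{O}(4)$}, Ann. of Math. \textbf{117} (1983).

\bibitem[HS21]{HS} F.~Hebestreit and W.~Steimle, \emph{Stable moduli spaces of hermitian forms}, arXiv:2103.13911.

\bibitem[KK25]{KK} M.~Krannich and A.~Kupers, \emph{Pontryagin--Weiss classes and a rational decomposition of spheres}, preprint, 2025.

\bibitem[KM63]{KM} M.~A. Kervaire and J.~W. Milnor, \emph{Groups of homotopy spheres. I}, Ann. of Math. \textbf{77} (1963).

\bibitem[KrRW20]{KrRW} M.~Krannich and O.~Randal-Williams, \emph{Mapping class groups of simply connected high-dimensional manifolds need not be arithmetic}, C. R. Math. Acad. Sci. Paris \textbf{358} (2020).

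\bibitem[KRW20]{KRW} A.~Kupers and O.~Randal-Williams, \emph{On diffeomorphisms of even-dimensional discs}, arXiv:2007.13884.

\bibitem[KS77]{KS} R.~C. Kirby and L.~C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Stud. 88, 1977.

\bibitem[Kup19]{Kup} A.~Kupers, \emph{Some finiteness results for groups of automorphisms of manifolds}, Geom. Topol. \textbf{23} (2019).

\bibitem[Lur18]{Lur} J.~Lurie, \emph{Spectral algebraic geometry}, book draft, 2018.

\bibitem[Mey72]{Mey} W.~Meyer, \emph{Die Signatur von lokalen Koeffizientensystemen und Faserb\"undeln}, Bonn. Math. Schr. \textbf{53} (1972).

\bibitem[MvdK02]{MvdK} B.~Mirzaii and W.~van der Kallen, \emph{Homology stability for unitary groups}, Doc. Math. \textbf{7} (2002).

\bibitem[RW24]{RW} O.~Randal-Williams, \emph{The family signature theorem}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{154} (2024).

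\bibitem[RWW17]{RWW} O.~Randal-Williams and N.~Wahl, \emph{Homological stability for automorphism groups}, Adv. Math. \textbf{318} (2017).

\bibitem[Sul74]{Sul} D.~Sullivan, \emph{Genetics of homotopy theory and the Adams conjecture}, Ann. of Math. \textbf{100} (1974).

\bibitem[SW92]{SW} A.~A. Suslin and M.~Wodzicki, \emph{Excision in algebraic $K$-theory}, Ann. of Math. \textbf{136} (1992).

\bibitem[Wei86]{W86} M.~Weiss, \emph{Sph\`eres exotiques et l'espace de Whitehead}, C. R. Acad. Sci. Paris \textbf{303} (1986).

\bibitem[Wei93]{W93} M.~Weiss, \emph{Pinching and concordance theory}, J. Differential Geom. \textbf{38} (1993).

\bibitem[Wei21]{W21} M.~Weiss, \emph{Rational Pontryagin classes of Euclidean fiber bundles}, Geom. Topol. \textbf{25} (2021).

\bibitem[Zee57]{Zee} E.~C. Zeeman, \emph{A proof of the comparison theorem for spectral sequences}, Proc. Cambridge Philos. Soc. \textbf{53} (1957).

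\end{thebibliography}
\end{document}
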